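# The smooth classification of complete intersection surfaces of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two complete intersection surfaces of sufficiently large total degree are diffeomorphic if and only if they have the same total degree, Pontryagin class and Euler characteristic. Thus the Sullivan Conjecture, which is usually stated in complex dimension at least $3$, also holds for smooth $4$-manifolds, with at most finitely many exceptions.

Surgery is not available in this dimension. We replace it by a stable classification of the Lefschetz pencils on certain branched covers of the plane, with a bound on the number of fibre sums which does not involve the genus. The $S$-unit theorem then shows that almost every pair of complete intersections with the same invariants already contains enough fibre sums.

## 1. Introduction

### 1.1. Complete intersection surfaces and the Sullivan Conjecture

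Let $\underline d=\{d_1,\dots,d_k\}$ be a multiset of integers $d_i\ge2$. Generic hypersurfaces of these degrees in $\mathbb CP^{k+2}$ meet in a simply-connected $4$-manifold $X_2(\underline d)$, whose diffeomorphism type depends only on $\underline d$. All diffeomorphisms and homeomorphisms will preserve orientation. Put
$$d=\prod d_i,\qquad s=\sum(d_i-1),\qquad s_2=\sum(d_i^2-1).$$
If $H$ is the hyperplane class, then
$$c_1=(3-s)H,\qquad p_1=(3-s_2)H^2,\qquad \chi=\tfrac d2\bigl((s-3)^2+s_2-3\bigr).\tag{1}$$

**Definition 1.1** (cf. [C-N]). The *Sullivan data* of $X_2(\underline d)$ is the triple $SD_2(\underline d)=(d,\,3-s_2,\,\chi)$.

The Sullivan Conjecture asserts that the analogous data determines a complete intersection of complex dimension at least $3$ up to diffeomorphism. Our main result concerns dimension $2$.

**Theorem 1.2.** *There is a constant $d_0$ such that if $SD_2(\underline d)=SD_2(\underline d')$ and $d\ge d_0$, then $X_2(\underline d)$ is diffeomorphic to $X_2(\underline d')$.*

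There is no restriction on the codimension or on the individual degrees, so only finitely many multidegrees are left out. The proof does not give a value for $d_0$, and we do not know whether there really are exceptions.

### 1.2. Background and an application

In dimensions at least $3$ the conjecture has been studied using modified surgery. Kreck and Traving [Kr] proved it for highly divisible total degrees, Crowley and Nagy [C-N] proved it in dimension $4$, and Shen [Sh] treated dimensions $5$ and $6$. A proof in all dimensions at least $3$ is given in the recent preprint [SC].

For surfaces, Freedman's theorem [Fr] gives the topological classification. Ebeling [Eb] found homeomorphic complete intersections which are distinguished smoothly by the divisibility of the canonical class. The difficulty has been to construct diffeomorphisms. For other surfaces of general type this was done by Catanese and Wajnryb [C-W], and recently for Horikawa surfaces by Akhmedov, Auroux and Katzarkov [A-K, A-A-K].

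Theorem 1.2 shows that in large degree there is no obstruction besides the one in Ebeling's example.

**Corollary 1.3.** *If $d$ is sufficiently large, then the following are equivalent:*

1. *$X_2(\underline d)$ and $X_2(\underline d')$ are diffeomorphic;*
2. *they are homeomorphic and their canonical classes have the same divisibility;*
3. *$SD_2(\underline d)=SD_2(\underline d')$.*

**Example 1.4.** By (1), the surfaces $X_2(6u,6u,6u,2u,2u,2u,2u)$ and $X_2(8u,4u,4u,3u,3u,3u,u)$ have the same Sullivan data. Hence they are diffeomorphic for all large $u$.

### 1.3. The outline of the proof of Theorem 1.2

We work with a slightly larger class of surfaces.

**Definition 1.5.** A *type* $\tau$ is a finite list of *factors* $(b_i,e_i)$ with $b_i\ge2$ and $e_i\ge1$. The surface $R(\tau)$ is cut out of the total space of $\bigoplus\mathcal O(e_i)\to\mathbb CP^2$ by generic equations $Q_i=0$, where $Q_i$ is monic of degree $b_i$ in the $i$th fibre coordinate $y_i$ and does not involve the others. Put
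$$W=\prod b_i,\qquad s=\sum(b_i-1)e_i,\qquad s_2=\sum(b_i^2-1)e_i^2 .$$
The *degree* of the factor $(b,e)$ is $be$. The factor is *good* if $b\geq5$, or if $b\ge3$ and $be\ge8$.

Thus $R(\tau)$ is a $W$-fold branched cover of the plane, (1) holds for it with $W$ in place of $d$, and $X_2(\underline d)$ has type $((d_i,1))_i$. A pencil of lines induces a Lefschetz pencil on $R(\tau)$, with a monodromy factorisation $F_\tau$. Most of the paper is devoted to the following result.

**Theorem 1.6.** *There is a constant $C$ with the following property. Let $\tau,\tau'$ have the same $W$, $s$ and $s_2$, with $W\ge C$, and let each have a good factor of degree at least $n$. Then the fibres can be identified so that $F_\tau^m$ and $F_{\tau'}^m$ are Hurwitz equivalent for every $m\ge C(s/n)^2$.*

The closest earlier result is Auroux's classification of Lefschetz fibrations up to an unspecified number of fibre sums [A]. We use his idea of absorbing negative Dehn twists in a central factorisation. Our monodromy preserves a framing of the fibre, so we also rely on the theory of framed mapping class groups [C-S, P-S, RW]. The new point is the bound on $m$.

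To obtain it we degenerate $R(\tau)$ to a union of planes, in the spirit of Moishezon and Teicher [M-T]. This cuts the fibre into planar *sheets* and *cells* of bounded genus. We then transform $F_\tau$ into $F_{\tau'}$ by relations of bounded size, keeping all but boundedly many negative twists inside the cells. Since the cells are disjoint, a few copies of $F_\tau$ absorb all of these twists at once.

To apply Theorem 1.6 we write $X_2(\underline d)$ and $X_2(\underline d')$ as fibre products of $R(\tau)$ and $R(\tau')$ with a common $m$-fold cover of the plane. Such a fibre product depends on $R(\tau)$ only through $F_\tau^m$. The common cover is built from common divisors of the $d_i$ and the $d'_j$, and it is large enough in all but finitely many cases.

Section 2 contains preliminaries and Section 3 describes the pencils. Sections 4 and 5 develop the calculus of cells, and Section 6 applies it to prove Theorem 1.6. Section 7 contains the arithmetic and the proofs of Theorem 1.2 and Corollary 1.3.

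## 2. Preliminaries

### 2.1. Framed surfaces

Let $S$ be a compact connected oriented surface with non-empty boundary, and let $\phi$ be a framing, taken up to homotopy relative to $\partial S$. We write $\phi(c)$ for the winding number of an oriented curve. The winding numbers of the boundary curves of a subsurface add up to its Euler characteristic. The formula $q(c)=\phi(c)+1$ defines a quadratic form on $H_1(S;\mathbb Z/2)$.

A simple closed curve is *admissible* if it is non-separating and has winding number $0$. The right-handed Dehn twist about it is an *admissible twist*.

The framings with given boundary values form a torsor over $H^1(S,\partial S)\cong H_1(S)$. For $f\in\mathrm{Mod}(S)$ put $\Delta(f)=f^*\phi-\phi$, so that $\Delta(T_c)=\pm\phi(c)[c]$. The *framed mapping class group* is $G(S)=\Delta^{-1}(0)$.

**Theorem 2.1.** *Let $S$ have genus $g$.*

*(a)* [RW, §2.4] *If $g\ge2$, the framings with given boundary values form two orbits under $\mathrm{Mod}(S)$, distinguished by an Arf invariant. The Arf invariants of $\phi+x$ and $\phi$ differ by $q(x)$.*

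*(b)* [C-S, Theorem B and §5] *If $g\ge5$, then $G(S)$ is generated by finitely many admissible twists. If $S$ is a regular neighbourhood of $S_0\cup c$, where $S_0$ has genus at least $5$ and $c$ is admissible and meets $S_0$ in one arc, then $G(S_0)$ and $T_c$ generate $G(S)$.*

*(c)* [P-S, Theorem A] *If $g\ge5$ and $S$ is the Milnor fibre of a plane curve singularity not of type $A$ or $D$, then the geometric monodromy group is $G(S)$.*

*(d)* [RW, §1.1] *If $g\ge10$, then $H_1(G(S))\cong\mathbb Z/24$ and $H_2(G(S))=0$.*

For (d), Randal-Williams identifies these groups with the homology of $\Omega_0^\infty\mathbb S^{-2}$. This space has $\pi_1=\mathbb Z/24$ and $\pi_2=0$.

By (a), if $g\ge2$ then the winding numbers of closed curves are determined up to diffeomorphism by those of the boundary curves and, when all of these are odd, by the Arf invariant of $q$.

**Lemma 2.2.** *Consider embeddings of a possibly disconnected surface $N$ in $S$ whose complements are connected and have genus at least $2$.*

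*(a) If one such embedding exists, then every framing of $N$ with the correct winding numbers on $N\cap\partial S$ is induced by such an embedding.*

*(b) Two such embeddings in the interior of $S$ which induce the same winding numbers differ by an element of $G(S)$.*

*Proof.* For (a), extend the framing over the complement so that its Arf invariant is that of $\phi$, and apply Theorem 2.1(a). For (b), choose $f\in\mathrm{Mod}(S)$ relating the embeddings. Then $\Delta(f)$ is supported in the complement of $N$, and $q(\Delta(f))=0$. So $f$ can be corrected by a mapping class of the complement. ∎

In particular, if $g\ge3$ then all admissible twists are conjugate in $G(S)$.

### 2.2. Words and derivations

A *word* is a finite sequence of admissible twists and their inverses. Its *length* is the number of positive letters minus the number of negative ones. A *Hurwitz move* replaces adjacent positive letters $t,t'$ by $t',\,t'^{-1}tt'$, or conversely. Let $M$ be the monoid of positive words modulo Hurwitz moves. A *derivation* is a sequence of Hurwitz moves and of insertions and deletions of cancelling pairs of letters.

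**Lemma 2.3.** *If $g\ge10$, then two words with the same product and length are joined by a derivation. The lengths of the words with trivial product form the group $24\mathbb Z$.*

*Proof.* Words modulo derivations form a central extension of $G(S)$, whose abelianisation is $\mathbb Z$, given by length. If $Z$ is the kernel of the extension, then
$$H_2(G(S))\to Z\to\mathbb Z\to H_1(G(S))\to0$$
is exact. Apply Theorem 2.1(d). ∎

Let $K$ be a positive word whose product is central and whose letters generate $G(S)$. Then $K$ equals each of its $G(S)$-conjugates in $M$ [A, Lemma 6]. So $K$ is central in $M$ and is divisible by every letter.

For $u\in M$ let $\|u\|$ be the least $c$ such that $u$ divides $K^c$. Left and right divisibility agree. This norm is subadditive and invariant under conjugation. Inserting a letter anywhere in a word increases its norm by $0$ or $1$, since Hurwitz moves carry that letter to the end without changing the others.

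For any word $u$, let $u^-$ be obtained by deleting the positive letters and inverting what remains. The *width* of a derivation is the maximum of $\|u^-\|$ over the words occurring in it.

**Lemma 2.4.** *If positive words $u_0,u_1$ are joined by a derivation of width at most $c$, then $K^{2c}u_0=K^{2c}u_1$ in $M$.*

*Proof.* Move the negative letters of $u$ to the right, conjugating the positive letters which they pass. This gives a word $u^+(u^-)^{-1}$. A Hurwitz move does not change $(u^+,u^-)\in M\times M$. Inserting a cancelling pair replaces it by $(u^+t,u^-t)$ for some letter $t$.

For each $u$ in the derivation choose $E(u)\in M$ with $E(u)u^-=K^cu^+$. If $u,u'$ are consecutive, then $E(u)v=E(u')v$, where $v$ is the longer of $u^-$ and $u'^-$. Since $v$ divides $K^c$, we get $K^cE(u)=K^cE(u')$. Finally, $E(u)=K^cu$ when $u$ is positive. ∎

## 3. The pencil on a cover of the plane

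Choose affine coordinates $(x,t)$, and consider the pencil of lines $t=\mathrm{const}$, with centre $o$. Let $\Sigma$ be the part of a regular fibre of $R(\tau)$ lying over a large disc in the $x$-line. It is framed by the form $dx/\prod(\partial Q_i/\partial y_i)$, and has $W$ boundary components, each of winding number $1-s$. Vanishing cycles have winding number $0$. The product of $F=F_\tau$ is the product $T_\partial$ of all the boundary twists. We write $G=G(\Sigma)$.

**Remark 3.1.** We will use non-generic equations as follows. Suppose that the coefficients of the $Q_i$ are holomorphic on a bidisc $D_x\times D_t$, that there is no branching over $\partial D_x\times D_t$, and that the fibres over $\partial D_t$ are smooth. A fibre is singular when one of the curves $Q_i=0$ is singular or two of them share a branch point, and generically this produces only nodes. So a generic small perturbation is a Lefschetz fibration, possibly with several nodes in a fibre. We call its factorisation the *local word*. The non-generic perturbations have positive complex codimension. Hence, up to Hurwitz moves, the local word is invariant under deformations which preserve the two boundary conditions.

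We may *split* a factor $(bb',e)$ into $(b,e)$ and $(b',be)$ without changing $W,s,s_2$, the manifold $R(\tau)$ or the pair $(\Sigma,F)$. Indeed, consider the equations $Q(y)=\lambda y'$, $Q'(y')=0$. For $\lambda=0$ they define the two factors, and for small $\lambda\ne0$ eliminating $y'$ gives the single one.

Recall that the Milnor fibre of $y^b-x^n$ retracts onto the join of the $b$th and $n$th roots of unity. The joins of pairs of consecutive roots give a distinguished basis of vanishing cycles [Ph]. We call them *Pham cycles*.

The next result is a framed and weighted version of a theorem of Banerjee and Salter [B-S].

**Proposition 3.2.** *If $\tau$ has a good factor, then the letters of $F$ are admissible and generate $G$.*

*Proof.* Use equations $y_i^{b_i}=f_i(x,t)$ whose branch curves are close to a generic union of lines. Call the zeros of $f_i$ on the $x$-line the branch points of colour $i$, and join all branch points to a base point by a standard system of arcs. The preimage of these arcs is a spine of $\Sigma$. Its vertices are the ramification points and the points $v\in\prod\{0,\dots,b_i-1\}$ over the base point.

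In the pencil, every two branch points collide along the union of their arcs. The resulting singularities are $y_i^{b_i}-x^2$ if both have colour $i$, and $y_i^{b_i}-y_{i'}^{b_{i'}}$ if the colours are $i\ne i'$. Their Pham cycles are the $4$-cycles of the spine through $v,v+1_i$ and the $8$-cycles through $v,\,v+1_i,\,v+1_i+1_{i'},\,v+1_{i'}$. Each of these cycles meets another one exactly once, so they are admissible.

Let the good factor have colour $1$. By Theorem 2.1(c), the monodromy group contains $G(S_0)$, where $S_0$ is a neighbourhood of a component of the colour $1$ part of the spine. We enlarge this component one colour at a time.

Suppose that we have a component of the part with colours less than $i$. Call its translates $v_i=0,1,\dots$ the layers, and fix a branch point of colour $i$. To reach the next layer, add the $8$-cycles for this point along the lexicographic spanning tree of the current layer. Then use its other $8$-cycles to complete the new layer. When all layers are present, add the other branch points of colour $i$ using $4$-cycles. If indices are taken in increasing order, each cycle used meets the graph already constructed in a path. So Theorem 2.1(b) applies at every step. ∎

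**Proposition 3.3.** *Let $\tau,\tau'$ have good factors and the same $W,s,s_2$. Then their fibres can be identified preserving the winding numbers of closed curves. The words $F_\tau,F_{\tau'}$ have the same length, which is $O(Ws^2)$.*

*Proof.* The genus of the fibre and the number of nodes are determined by $W$, $s$ and $\chi(R(\tau))$, and $s_2\le3s^2$. It remains to compare the Arf invariants when $s$ is even.

In that case the closed fibre is characteristic. The vanishing cycles span its homology, so $H_1(R(\tau))=0$. Both $q$ and Rokhlin's quadratic form take the value $1$ on vanishing cycles, so the two forms agree. By Rokhlin's congruence [F-K], the Arf invariant is $(\mathrm{sign}\,R(\tau)-W)/8$ mod $2$. This is determined by $W$ and $s_2$. ∎

**Proposition 3.4.** *Let $P$ be a complete intersection surface of total degree $m$, regarded as a cover of $\mathbb CP^2$. If $F_\tau^m$ and $F_{\tau'}^m$ are Hurwitz equivalent, then the generic fibre products $R(\tau)\times_{\mathbb CP^2}P$ and $R(\tau')\times_{\mathbb CP^2}P$ are diffeomorphic.*

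*Proof.* Let $B$ be a small ball about $o$, and let $R^\circ\to\mathbb CP^1$ be the fibration on the part of $R(\tau)$ outside $B$. Apply to $P$ a projective transformation contracting strongly towards $o$. Outside $B$ it becomes a small perturbation of the cone over a smooth curve $Y$, which has a map $f\colon Y\to\mathbb CP^1$ of degree $m$. So the fibre product is the union of $f^*R^\circ$ and $W$ copies of $P|_B$, and the gluing does not depend on $\tau$.

We may assume that the branch values of $f$ lie in a disc over which both fibrations are trivial. The preimage of the complementary disc consists of $m$ discs, which we join by bands into one disc $D\subset Y$. Outside $D$ both pull-backs are products. Over $D$ they are the Lefschetz fibrations given by $F_\tau^m$ and $F_{\tau'}^m$.

Hurwitz equivalence gives an isomorphism over $D$ which is the identity on the horizontal boundary and on one fibre over $\partial D$. The components of $\mathrm{Diff}(\Sigma,\partial\Sigma)$ are contractible [E-S], so we can isotope it to the identity over $\partial D$. It then extends by the identity. ∎

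## 4. Models and lifts

In Sections 4–6 we fix $\tau$ and $\tau'$ as in Theorem 1.6 and identify their fibres with $\Sigma$ by Proposition 3.3. The terms *bounded* and *finite list*, and the notation $O(\cdot)$, refer to bounds and lists independent of the types. The constant $L$ is an upper bound for the number of cells involved in any one operation in Sections 5.3 and 6. It depends only on the numerical constants in Definition 5.1. We assume that $W$, and hence $s\ge\log_2W$, is large compared with $L$.

We write $u\simeq u'$ if the words are joined by a derivation of width $O((s/n)^2)$, both for $K=F_\tau$ and for $K=F_{\tau'}$. Concatenating derivations does not increase their maximal width. So an equivalence with a fixed implied constant may be used any number of times. Our goal is $F_\tau\simeq F_{\tau'}$.

### 4.1. Sheets and cells

**Definition 4.1.** A *model* is a decomposition of $\Sigma$ along disjoint curves, called *holes*, into connected pieces, called *sheets* and *cells*, with the following properties.

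- Each sheet is planar and contains exactly one component of $\partial\Sigma$. Cells contain none.
- Each hole lies between a sheet and a cell. A sheet and a cell share at most one hole.
- The *weight* $\mu_h=1-\phi(h)$ of a hole, oriented as the boundary of its cell, is bounded and at least $32$. Each cell has boundedly many holes.
- There are $L+2$ disjoint *connecting sets* of cells, that is, sets whose union with all the sheets is connected.

The weights in a sheet add up to $s$, so the number of cells is comparable to $Ws$. A cell has genus $1+\sum(\mu_h/2-1)\ge16$.

We call elements of $\prod_U\mathrm{Mod}(U)$, where $U$ runs over the cells, *internal*. An *internal letter* is an admissible twist of a cell, or its inverse. The map $\bigoplus H_1(U)\to H_1(\Sigma)$ is injective, because every sheet meets $\partial\Sigma$. So an internal element of $G$ lies in $\prod G(U)$ and is a product of internal letters.

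**Lemma 4.2.** *A positive word of internal letters, with $O(s)$ letters in each cell, has norm $O((s/n)^2)$ with respect to both $F_\tau$ and $F_{\tau'}$.*

*Proof.* Consider $F=F_\tau$. We may assume that its good factor $(b,e)$ has degree exactly $n$. Specialise the equation of this factor to $y^b=x^n-t^n$. There are $W/b$ singular points over the origin. The local word at each is $\kappa^n$, where $\kappa$ is the word of Pham cycles of $y^b-x^n$. So $F$ is divisible by $W/b$ disjointly supported copies of $\kappa^n$.

Fix a constant $j$, prime to $3$, so large that the Milnor fibre $S_j$ of $y^3-x^j$ contains every cell with connected complement (Lemma 2.2(a)). The surface $S_j$ has one boundary component. Let $\kappa_j$ be its word of Pham cycles. The product of $\kappa_j^{3j}$ is the boundary twist, so by Theorem 2.1(c) this word is divisible by every admissible twist of $S_j$.

Suppose that $n\ge3j$. Dividing the two sets of roots of unity into runs of lengths $3$ and $j$ gives at least $Wn/10j$ disjoint copies of $S_j$ in $\Sigma$. By deleting letters we see that $F$ is divisible by the product of the words $\kappa_j^n$ on these copies. Hence $F$ is divisible by every positive word consisting of at most $\lfloor n/3j\rfloor$ admissible twists in each copy.

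Divide the cells into $O(s/n)$ classes, each of which misses a connecting set and has fewer members than there are copies of $S_j$. By Lemma 2.2(b), an element of $G$ moves the cells of one class into distinct copies. So the letters in one class form a word of norm $O(s/n)$, which gives the result.

If $n<3j$, take one Pham cycle from each copy of $\kappa$. By Lemma 2.2(b), any product of at most $W/b$ positive internal letters from distinct cells divides $F$. This gives the bound $O(s^2)$, which suffices since $n$ is bounded. ∎

### 4.2. Events and blocks

We *mark* each cell by identifying it with a framed surface from a finite list, preserving the winding numbers of closed curves. Each surface in the list carries a multicurve which contains its boundary. Let $\mathcal A=\prod\mathcal A_U$ be the free abelian group generated by the twists about the resulting curves. The restriction of $\Delta$ to $\mathcal A$ is a homomorphism.

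An *event* consists of at most $L$ cells and, in some of the sheets, a disc whose holes all belong to these cells. Each disc is identified with a standard disc with holes. The *support* $N$ of the event is the union of its discs and cells. The complement of $N$ is connected, since it contains a connecting set.

We identify the event with the pure braid $\xi$ which gives the holes in each disc $D$ a full twist. As a mapping class,
$$\xi=\prod_D\Bigl(T_{\partial D}\prod_{h\subset D}T_h^{-1}\Bigr).$$
It commutes with all internal elements. An event is *trivial* if it has no discs. It is a *corner* if it consists of one disc with two holes and the two adjacent cells.

The markings identify $N$ with one of finitely many surfaces, up to twisting about the holes. Holes have non-zero winding numbers, so we can use this twisting to put the winding numbers on $N$ into a finite list as well. A word on $N$ is *bounded* if under such an identification it belongs to a finite list.

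A *block* on $N$ is a product of boundedly many words $aua^{-1}$, conjugated letter by letter. Here $u$ is a bounded word on the support $N'\subset N$ of an event, in one of finitely many positions, and $a\in\mathcal A$ commutes with the product of $u$ and preserves the winding numbers on $N'$.

**Lemma 4.3.** *Two blocks on $N$ with the same product and length are joined by a derivation in which every word has boundedly many negative letters.*

*Proof.* Suppose first that both are bounded words. By Lemma 2.2, the surface $N$ lies in a subsurface of bounded genus at least $10$, and the pair can be taken from a finite list. The letters are admissible in this subsurface. So Lemma 2.3 gives a derivation, and finitely many derivations cover all cases.

In general, the elements $a$ which are allowed for a given $u$ form a finitely generated group. For a generator $g$, the relation $gug^{-1}=u$ is of the kind just treated, and so is each of its conjugates under this group. Thus we can remove $a$ one generator at a time. ∎

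### 4.3. Lifts

Let $\boldsymbol\xi=(\xi_1,\dots,\xi_r)$ be a sequence of events whose product is the full twist in every sheet, and in which each cell occurs $O(s)$ times. We always append one trivial event for each cell. Put $\pi_j=\xi_1\cdots\xi_j$. In each cell $U$ fix a bounded internal word $\zeta_U$ of length $24$ with trivial product (Lemma 2.3).

**Definition 4.4.** A *lift* of $\boldsymbol\xi$ is a word $B_1\cdots B_rZ$ with product $T_\partial$ and the same length as $F$, such that:

- $B_j$ is a block on the support of $\xi_j$, and its negative letters are internal;
- the product of $B_1\cdots B_j$ is $\pi_ja_jz_j$, where $a_j\in\mathcal A$, and $z_j$ is an internal element which commutes with $\mathcal A$ and whose components belong to a finite list;
- $Z$ is a product of words $\zeta_U^{\pm1}$, spread as evenly as possible over the cells.

A *reduced lift* is a lift for the multicurve which consists of the holes only.

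The factor $Z$ only adjusts the length, and has $O(s)$ letters in each cell. The elements $a_{j-1}^{-1}a_j$ are bounded, so each component of $a_j$ has size $O(s)$.

**Proposition 4.5.** *If $u$ is a lift of $\boldsymbol\xi$ and $u'$ is a reduced lift of $\boldsymbol\xi$, then $u\simeq u'$.*

*Proof.* The $j$th partial products differ by the internal element $a_j^{-1}a'_j\,z_j^{-1}z'_j\in G$. So $\Delta(a_j^{-1}a_j')$ is bounded on each cell. We can therefore write this element as $g_jc_j$, where $g_j\in\mathcal A\cap G$ and the components of $c_j\in G$ belong to a finite list. We make these choices so that they change only on the support of $\xi_j$ and are trivial for $j=0$ and $j=r$.

Fix bounded internal words for the components of $c_j$ and for a basis of each $\mathcal A_U\cap G$. Then $g_jc_j$ is an internal word with $O(s)$ letters in each cell. We pass from $j=r$ to $j=0$ through the words
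$$B_1\cdots B_j\cdot g_jc_j\cdot B'_{j+1}\cdots B'_r\cdot Z_j,$$
where $Z_j$ is a product of words $\zeta_U^{\pm1}$.

To pass from $j$ to $j-1$, first commute the letters in cells outside the support past $B_j$. Next move the rest of $g_j$ past $B_j$, one generator at a time, using Lemma 4.3. This is possible because $\mathcal A$ commutes with the product of $B_j$. On the support, the same lemma replaces
$$B_j\,c_j\quad\text{by}\quad(g_j^{-1}g_{j-1})\,c_{j-1}\,B'_j\,\zeta_U^k,$$
where $U$ is a cell of the event, and $g_j^{-1}g_{j-1}$ and $k$ are bounded. Now sort and cancel generators to obtain the word for $g_{j-1}$. Finally move $\zeta_U^k$ to the end. It passes one letter at a time, leaving that letter unchanged because its product is trivial.

When $j=0$, we turn $Z_0$ into $Z'$ by cancelling opposite factors and using the relations $\zeta_U=\zeta_{U'}$, which follow from Lemma 4.3.

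At every stage all but boundedly many negative letters are internal, and there are $O(s)$ of them in each cell. Lemma 4.2 bounds the width. ∎

To prevent constants from accumulating, we single out one reduced lift.

**Construction 4.6.** Let $\Lambda_U\subset H_1(U)$ be spanned by the holes. On the group generated by the twists about all but one of the holes of $U$, the map $\Delta$ is injective and its image has finite index in $\Lambda_U$. For each coset which contains a value of $\Delta$ on $\mathrm{Mod}(U)$, fix one such mapping class.

Suppose that each $\xi_j$ is, up to an internal element, the product of a word on its support whose negative letters are internal. This holds if $\boldsymbol\xi$ has a lift. Since $\Delta(\pi_j)\in\bigoplus\Lambda_U$, there is then a unique element $\hat\pi_j=\pi_ja_jz_j\in G$ with $a_j$ in the groups just described and $z_j$ made of the chosen mapping classes.

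The elements $\hat\pi_{j-1}^{-1}\hat\pi_j$ belong to a finite list. For each of them fix a word on its support with internal negative letters. As $\pi_r=T_\partial\prod T_h^{-1}$, bounded internal words at the final trivial events correct the total product to $T_\partial$. Adding $Z$ gives the *standard lift* $V(\boldsymbol\xi)$.

**Lemma 4.7.** *Up to $\simeq$, the word $V(\boldsymbol\xi)$ is independent of the markings. For sequences of corners it is also invariant under Hurwitz moves of $\boldsymbol\xi$.*

*Proof.* Up to finitely many possibilities, two markings of $U$ differ by a mapping class which preserves the winding numbers of closed curves. These classes form an extension of a subgroup of $\Lambda_U$ by $G(U)$, so they form a finitely generated group. If two markings differ by a generator, then the standard lift for one is a reduced lift for the other, and Proposition 4.5 applies.

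For a Hurwitz move, carry the letters of $B_j$ past $B_{j+1}$, conjugating them by its product. This takes boundedly many steps. The result is a reduced lift of the new sequence, since the new $z_j$ is $z_{j-1}z_j^{-1}z_{j+1}$. Apply Proposition 4.5 to return to the standard lift before making the next move. ∎

## 5. Changing the model

### 5.1. Good models

**Definition 5.1.** A model is *good* if it has the following properties.

- All weights are at most $448$, and each cell has at most $2^{448}$ holes.
- Certain cells are *special*, and each sheet meets exactly one of them. A special cell has at least $64$ holes, each of weight at least $64$.
- The other cells, called *ordinary*, have holes of even weight.
- A cell with only one hole has weight $32$ and Arf invariant $0$. We call it a *handle*.
- There are $2L+2$ disjoint connecting sets.

The next lemma is what allows us to keep the negative letters inside the cells.

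**Lemma 5.2.** *In a good model, every corner is, up to an internal element, the product of a positive word on its support.*

*Proof.* Let $c$ bound the disc, let $h\subset U$ and $h'\subset U'$ be the holes, with weights $\mu$ and $\mu'$, and put $r=\mu+\mu'-1=-\phi(c)$. We may assume that $U'$ is ordinary.

In $U'$ choose a curve $f'$ which together with $h'$ bounds a subsurface of genus $\mu'/2$. Then $\phi(f')=-1$. If $U'$ is a handle, use all of $U'$ and regard $f'$ as bounding a disc. We will choose $f\subset U$ similarly. It suffices to write $T_c$ times powers of $T_f$ and $T_{f'}$ as a positive word on the surface $N_0$ bounded by $c$, $f$ and $f'$.

*Suppose that $U$ is special.* Its genus exceeds $1900$, so we can choose $f$ to cut off genus $\mu+\mu'/2-1$. The boundary winding numbers of $N_0$ are then $(-r,-r,-1)$, as for the Milnor fibre of $xy(x^r+y)$. If the Arf invariant is defined, we match it by the choice of $f$ (Lemma 2.2(a)). The $(2r+1)$st power of the monodromy of this singularity is $T_cT_fT_{f'}^{\,r}$.

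*Suppose that $U$ is ordinary.* Choose $f$ in the same way as $f'$. Then $N_0$ has boundary winding numbers $(-r,-1,-1)$, with $r$ odd. Consider the Lefschetz fibration over the $t$-plane
$$y^2=x^r-x+t^{2r},$$
framed by $dx/y$. It has the disjoint sections $(0,t^r)$ and $(1,-t^r)$. Removing discs about them gives a fibre with the same boundary winding numbers as $N_0$, and the vanishing cycles are admissible. Rescaling $x$ by $t^2$ and $y$ by $t^r$ shows that the monodromy at infinity is $T_c$ times twists about the two new boundary curves.

If one of the cells is not a handle, we match the Arf invariant by the choice of $f$ or $f'$. If both are handles, then $N_0$ has Arf invariant $0$. So does the fibre, because the $(2,r)$ torus knot has Arf invariant $0$ for $r=\mu+\mu'-1=63$ and for $r+2=65$; the relevant one is fixed by the following normalisation.

The curve $y^2=x^r+1$ has genus $(r-1)/2$ and boundary winding number $2-r$, whereas $N_0$ has genus $(r+1)/2$. So in the displayed fibration, its sections and the rescaling, the exponent is to be taken as $r+2=\mu+\mu'+1$. With this exponent the boundary winding numbers are $(-r,-1,-1)$, as required, and for two handles the exponent is $65\equiv1$ mod $8$. ∎

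Given a good model $\mathcal M$, factor the full twist in each sheet into corners, using the braid monodromy of a generic line arrangement. Any two such factorisations are Hurwitz equivalent, because the space of generic arrangements is connected. By Lemmas 5.2 and 4.7, the standard lift exists and is well defined up to $\simeq$. We denote it by $V(\mathcal M)$.

### 5.2. Moves

Choose at most $L$ cells of a good model which form a connected collection, two cells being adjacent if they meet a common sheet. In each sheet which they meet, choose a disc containing exactly their holes. The union $\tilde U$ of the discs and cells is a cell of a new model, the *merged* model. Two good models differ by a *move* if they have a common merged model.

**Proposition 5.3.** *If $\mathcal M$ and $\mathcal M'$ differ by a move, then $V(\mathcal M)\simeq V(\mathcal M')$.*

*Proof.* Let $\boldsymbol\xi$ consist of a trivial event at $\tilde U$ followed by the corners of generic line arrangements for the merged model. To get arrangements for $\mathcal M$, replace the line of each hole of $\tilde U$ by a narrow pencil of lines, and perturb its vertex. A corner involving $\tilde U$ becomes a bounded run of corners. The corners coming from the vertices can be put first, and together they replace the trivial event.

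Mark $\tilde U$ using $\mathcal M$, and include the holes of $\mathcal M$ in its multicurve. After grouping its blocks, $V(\mathcal M)$ is a lift of $\boldsymbol\xi$, up to redistributing $Z$. By Proposition 4.5, $V(\mathcal M)\simeq V(\boldsymbol\xi)$. The same holds for $\mathcal M'$, and $V(\boldsymbol\xi)$ is independent of the marking by Lemma 4.7. ∎

Moves are easy to construct. We may replace the chosen cells by any connected collection with the same total weight in each sheet, provided that each new cell has even total weight, not all of them are handles, and the result is good. Indeed, the new pieces glue to a surface with the same boundary and Euler characteristic as $\tilde U$. Frame it with the required winding numbers, adjust the Arf invariant in a cell which is not a handle, and apply Theorem 2.1(a).

### 5.3. Connecting two models

**Proposition 5.4.** *Let $\mathcal M,\mathcal M'$ be good models in which all weights are at least $64$. Then for some $g\in G$ the models $\mathcal M$ and $g\mathcal M'$ are joined by a sequence of moves.*

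*Proof.* We first bring both models to the same combinatorial form.

*Step 1.* Split a handle off every ordinary hole. Each sheet now has at least $s/448-1$ handles.

*Step 2.* A *tube* is a cell with two holes of weight $32$. If a cell $U$ meets the sheets $v$ and $v'$, then a move which keeps the weights of $U$ replaces a handle in each of them by a tube $vv'$. If $U$ meets $v'$ and $v''$, then a move replaces a tube $vv'$ and a handle in $v''$ by a tube $vv''$ and a handle in $v'$. So handles in any two sheets can be exchanged for a tube between them, and conversely.

Number the sheets, and install $2L+2$ tubes between each two consecutive ones. These supply the connecting sets from now on. By adding temporary tubes we can also make any bounded collection of cells connected, so connectedness no longer restricts our moves.

*Step 3.* Remove the ordinary cells other than the handles and the installed tubes, one at a time. Add their weights to the special holes in the same sheets, and split off handles to keep the special weights in $[64,96)$. At the end every special hole has the unique weight in this interval which is congruent to $s$ mod $32$.

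*Step 4.* Fix a partition of the sheets into parts of sizes between $64$ and $128$. If $s$ is odd, then $W$ is even and we take all sizes even. We make the special cells induce this partition, one part at a time. Take the unfinished special cells which meet the next part, and one more unfinished cell if there is one. Replace them by a cell on that part and by cells of allowed sizes on the remaining sheets. The number of remaining sheets is $0$ or at least $64$, and is even if $s$ is odd, so this is possible.

The two models now have the same incidences and weights, so some $f\in\mathrm{Mod}(\Sigma)$ carries the first to the second. The class $\Delta(f)$ has zero intersection with every hole, so it is a sum of classes $x_U\in H_1(U)$. We have $\sum q(x_U)=0$, and $q(x_U)=0$ for handles.

Let $U,U'$ be adjacent cells which are not handles. Choose a class with $q=1$ in each. By Theorem 2.1(a), their sum is realised by a mapping class of the merged cell. This gives a move which keeps the combinatorial form and changes the Arf invariants of both cells. By such moves we arrange that $q(x_U)=0$ for all $U$. Then an internal element corrects $f$ to an element of $G$. ∎

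## 6. The model of a cover of the plane

We now construct a good model $\mathcal M$ with $F_\tau\simeq V(\mathcal M)$.

### 6.1. A degeneration to planes

After splitting factors we may assume that each $b_i$ is $2$ or odd. Call a factor *large* if $b_i>64$, and *small* otherwise. We use the equations
$$\prod_{j=1}^{b_i}(y_i-p_{ij})=\varepsilon f_i,$$
where the forms $p_{ij}$ of degree $e_i$ depend on a parameter $\delta$, and $0<\varepsilon\ll\delta\ll1$. All forms are generic subject to the stated conditions. We usually omit the index $i$.

*Small factors.* Give a small factor $(b,e)$ a set of $e$ *slots*, each of weight $b-1$. We distribute the slots of all the small factors into groups numbered $0,1,2,\dots$.

If there is no large factor, then there are at least six small ones. In that case start group $0$ with slots from six different factors, and add slots until its weight is at least $64$. Otherwise start it empty. Pair off the remaining slots of weight $1$ as far as possible, and greedily form groups $1,2,\dots$ of even weight in $[64,128)$. Put the remainder, which has weight less than $64$, into group $0$.

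Choose linear forms $\lambda,\lambda_0,\lambda_1,\dots$. If $g(\sigma)$ is the group of the slot $\sigma$, set
$$p_j=\alpha_j\prod_\sigma\bigl(\lambda_{g(\sigma)}-\delta^3\gamma_{\sigma j}\lambda\bigr).$$

*Large factors.* Partition $\{1,\dots,b\}$ into *packets*: one packet $O$ of size $1$, and an odd number of packets of even sizes in $[64,192)$. Choose a linear form $\ell_J$ for each packet and a form $c$ of degree $e$. Put $p_J=\ell_J^e$. The index in $O$ is given the form $p_O$, and for $j\in J\ne O$ we set
$$p_j=p_J+\delta\alpha_j(p_J-p_O)+\delta^2\beta_jc .$$
For the first large factor, arrange the packets in pairs $J,J^*$ and require $\ell_J-\ell_{J^*}$ to be a multiple of $\lambda_0$.

The constants $\alpha,\beta,\gamma$ are generic but are taken from a fixed finite set. They depend only on the position of $j$ in its packet or small factor, of the packet in its pair, and of the slot in its group.

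For $\varepsilon=0$ the surface is a union of $W$ planes. Two planes whose indices differ in one factor meet over a curve $p_j=p_l$. As $\delta\to0$ these curves tend to the arrangement of lines
$$\lambda_g=0,\qquad\ell_J=\omega\ell_K\quad(\omega^e=1).$$
In a general fibre, the nodes near these lines are located as follows, to leading order in $\delta$:

| planes | position of the node |
|---|---|
| $j\in J$, $l\in K$, with $J,K,O$ distinct | $p_J-p_K=\delta(\alpha_l-\alpha_j)(p_J-p_O)$ |
| $j,l\in J$ | $p_J-p_O=-\delta c\,(\beta_j-\beta_l)/(\alpha_j-\alpha_l)$ |
| $j\in J$ and $O$ | $p_J-p_O=-\delta^2\beta_jc$ |
| $j,l$ in a small factor | $\lambda_g=\delta^3z\lambda$ |

In the last row, $z$ is a root of $\alpha_j\prod(z-\gamma_{\sigma j})=\alpha_l\prod(z-\gamma_{\sigma l})$, the products being over the slots of that factor in group $g$. In particular, the nodes on each component are distinct.

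Now let $\varepsilon>0$, and take a small disc in the $x$-line about each point of the arrangement. The components of the preimages of these discs which are not themselves discs are the cells. The complementary pieces are the sheets. The weight of a hole is the number of nodes which it encloses on the corresponding component. Declare the cells over $\lambda_0=0$ to be special.

**Lemma 6.1.** *This is a good model $\mathcal M$, and all its weights are at least $64$.*

*Proof.* Over $\lambda_g=0$ with $g\geq1$, each hole has the weight of group $g$. Over a line $\ell_J=\omega\ell_K$ other than $\lambda_0=0$, the weights are $|J|$ and $|K|$, or all $|J|$ if $K=O$. These are even and lie in $[64,192)$.

Every sheet has a hole over $\lambda_0=0$. Its weight is that of group $0$, plus a packet size if there is a large factor. So it lies between $64$ and $448$. The corresponding cell has at least $|J\cup J^*|>64$ holes if there is a large factor, and at least $2^6$ holes otherwise. A cell has at most $2^{448}$ holes, since $b\le2^{b-1}$. There are no handles.

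The dual graph of the nodal fibre contains the Cartesian product of the complete graphs on $b_i$ vertices. This has edge-connectivity $\sum(b_i-1)\ge\log_2W$. A cell contains boundedly many nodes, so the edge-connectivity of the hypergraph of cells tends to infinity with $W$. A $kr$-edge-connected hypergraph whose hyperedges have size at most $r$ contains $k$ disjoint connected spanning subhypergraphs [F-K-K]. This gives the connecting sets. ∎

### 6.2. The monodromy

**Proposition 6.2.** *We have $F_\tau\simeq V(\mathcal M)$.*

*Proof.* We show that $F_\tau$ is Hurwitz equivalent to a lift.

*Transport of the cells.* Consider the nodes inside one hole. By the table, they form at most three nested clusters, at the scales $\delta,\delta^2,\delta^3$. At each scale the configuration is a fixed labelled configuration, up to a complex affine map. We give each cell the multicurve consisting of its holes, the curves around these clusters and the vanishing circles of the nodes.

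This description is valid along the line of the cell, except at certain *critical points*. These are the points where it meets a line carrying another cell in one of the same sheets, and the zeros of $\lambda$ and of the forms $c,f_i$ belonging to the factors involved in the cell. Each cell has $O(s)$ critical points. Away from them the planar pieces of the cell move rigidly. So the cells have markings which are preserved by parallel transport up to $\mathcal A$.

*Multiple points.* Consider a critical point and a connected component of the cover over a small bidisc about it. By genericity, this component involves at most two groups of slots and at most four packets from each of at most two large factors. So it has bounded degree.

The number of lines involved is also bounded, except at a point $\ell_J=\ell_K=0$, where $e$ lines meet. Near such a point, with $K\ne O$, replace $p_K$ by
$$p_J-\prod_{\omega^e=1}(\ell_J-\omega\ell_K-\eta_\omega),$$
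where $\eta_1=0$ and the other $\eta_\omega$ are small and generic, with $\delta\ll|\eta_\omega|$. By Remark 3.1 this does not change the local word. It replaces the multiple point by double points and keeps the line $\lambda_0=0$ fixed. Each cell still has $O(s)$ critical points.

*Local words.* Each component over a critical point now defines an event. Around a small circle the holes make a full twist and the cells move rigidly. So the product of the local word is this event times an element of $\mathcal A$.

Only boundedly many of the functions $p_J-p_K,\lambda_g,\lambda,c,f_i$ enter the local equations. Each is a unit or has as its leading term a product of one or two distinct linear forms. On a small enough bidisc we can deform them to their leading terms, and the remaining units to constants, while preserving the boundary conditions of Remark 3.1 for small $\delta$ and $\varepsilon$. The leading terms vary in finitely many connected families, and $\alpha,\beta,\gamma$ belong to a finite set. Hence, up to Hurwitz moves, the local words and their framed supports belong to a finite list.

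Transporting these words to the base fibre along a distinguished system of paths changes the markings only by $\mathcal A$. So they become blocks, and $F_\tau$ is a lift of the resulting sequence $\boldsymbol\xi$ of events, with no negative letters.

Finally, perturb each multiple point in each sheet, which writes each event as a bounded product of corners. In every sheet we obtain the braid monodromy of a generic line arrangement. The standard lift of this sequence represents $V(\mathcal M)$, and after grouping its blocks it is a reduced lift of $\boldsymbol\xi$. Apply Proposition 4.5. ∎

*Proof of Theorem 1.6.* Let $\mathcal M,\mathcal M'$ be the models for $\tau,\tau'$. We change the identification of the fibres by the element $g$ of Proposition 5.4. Then Propositions 6.2, 5.3 and 5.4 give
$$F_\tau\simeq V(\mathcal M)\simeq V(\mathcal M')\simeq F_{\tau'}.$$
Let $c=O((s/n)^2)$ bound the width for both norms. Lemma 2.4 gives $F_\tau^{2c+1}=F_\tau^{2c}F_{\tau'}$ and $F_{\tau'}^{2c+1}=F_{\tau'}^{2c}F_\tau$. Both words are central in $M$. So for $m\ge4c$,
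$$F_\tau^m=F_\tau^{2c}F_{\tau'}^{m-2c}=F_{\tau'}^m.\qquad∎$$

## 7. Finding a common factor

Suppose that $SD_2(\underline d)=SD_2(\underline d')$. By (1), $d$ and $s_2$ agree, and either $s=s'$ or $s+s'=6$. If $s\le2$ and $s'\ge4$, then $d\le4<d'$. So $s=s'$.

Call the pair *reduced* if the two multidegrees are non-empty and have no degree in common. Deleting common degrees preserves the equalities of $d$, $s$ and $s_2$.

**Lemma 7.1.** *In a reduced pair, each multidegree has at least two entries, one of which is at least $5$.*

*Proof.* Every linear combination $h$ of $\log x$, $x-1$ and $x^2-1$ has the same sum over both multidegrees. If $h\ne0$, then $xh'(x)$ is a polynomial of degree at most $2$, so $h$ has at most two zeros in $(1,\infty)$, counted with multiplicity. We can prescribe two such zeros.

List all the degrees in increasing order. If the list changed sides at most twice, some $h$ would be positive on one side and negative on the other. So it changes sides at least three times, and each side has at least two entries. If all entries of $\underline d$ were at most $4$, this would force $2,4\in\underline d$ and $3\in\underline d'$. Then $3$ would divide only one of the total degrees. ∎

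We need the following consequence of the Subspace Theorem.

**Theorem 7.2** (Evertse [Ev]). *Fix $r$ and a finite set of primes, and let $x_1,\dots,x_r$ be non-zero integers composed of these primes.*

*(a) If no non-empty subsum vanishes, then $|\sum x_i|\ge c\max|x_i|^{1/2}$ for a constant $c>0$.*

*(b) Up to scaling, there are only finitely many solutions of $\sum x_i=0$ in which no proper non-empty subsum vanishes.*

**Proposition 7.3.** *For all but finitely many reduced pairs, $X_2(\underline d)$ and $X_2(\underline d')$ are diffeomorphic to $R(\tau)\times_{\mathbb CP^2}P$ and $R(\tau')\times_{\mathbb CP^2}P$, where $P$ is a complete intersection of total degree $m$, and $\tau,\tau',m$ satisfy the hypotheses of Theorem 1.6.*

*Proof.* Form the bipartite graph which joins $d_i$ to $d'_j$ when they have a common divisor greater than $1$. Choose a matching, and such a divisor $e$ for each of its edges. Split each matched factor $(d_i,1)$ into $(e,1)$ and $(d_i/e,e)$, omitting the latter if $d_i=e$. The factors $(e,1)$ define $P$. The remaining ones define types $\tau,\tau'$ with the same invariants. In this proof $s$ refers to $\underline d$, so it is an upper bound for the corresponding invariant of $\tau$.

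Let $\nu$ be the maximal size of a matching. By König's theorem there is a vertex cover of size $\nu$. On either side, the product of the degrees outside the cover divides the product of the cover degrees on the other side. So $d\le D^\nu$, where $D$ is the largest of all the degrees. Since $(x-1)/\log x$ is increasing, $s\le\nu(D-1)$. The largest degree $D'$ on the other side satisfies
$$D^2-1\le s_2\le(D'+1)s,$$
so $D'\ge D/2\nu$. Hence the largest degree on each side is at least $s/2\nu^2$.

*Case 1: $\nu$ is at least a suitable constant $\nu_0$.* Use $\lfloor\nu/2\rfloor-1$ edges of a maximal matching, avoiding a largest degree on each side. By Lemma 7.1 these two degrees give good factors. Both $m$ and $W$ are at least $2^{\nu/2-2}$, whereas $(s/n)^2\le4\nu^4$.

*Case 2: $\nu<\nu_0$, and some $g=\gcd(d_i,d'_j)$ is at least a suitable constant $g_0$.* We use only this edge. Let $k$ be the least divisor of $g$ with $k\ge3$. If $k\le\sqrt g$, take $e=g/k$. Otherwise $g\in\{k,2k\}$, and we take $e=k$. In both cases $m=e\ge\sqrt g$, which we may assume is large.

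If $W<C$, then the other degrees contribute less than $C$ to $s$ on each side. This gives $|d_i-d'_j|<C\le e$, so $d_i=d'_j$, which is excluded. Hence $W\ge C$.

It remains to find good factors with $s/n$ bounded. On each side the largest degree provides one, unless it is the matched degree and is at most $2e$. Suppose that $d_i$ is such a degree. We claim that another degree on its side is at least $\eta d_i$, where $\eta=1/20\nu_0$.

If not, then since $d\le(2\nu d_i)^\nu$, the other degrees contribute at most
$$\eta d_i\,\frac{\nu\log(2\nu d_i)}{\log(\eta d_i)}\le\frac{d_i}{10}$$
to $s$, for $g_0$ large. The largest degree $D''$ on the other side satisfies $d_i^2-1\le(D''+1)s$ and $D''\le s+1$. So $0.8\,d_i\le D''\le1.1\,d_i$, and all other degrees on that side are at most $0.3\,d_i+1<e$. Therefore $D''=d'_j$ and $|d_i-d'_j|<e$, a contradiction. This proves the claim.

*Case 3: $\nu<\nu_0$, and all the greatest common divisors are less than $g_0$.* We show that only finitely many pairs occur. All prime factors of $d$ are less than $g_0$. The degrees outside the cover are at most $g_0^\nu$, and there are $O(\log D)$ of them. Give the cover degrees a sign according to their side. The equality of the two values of $s$ shows that their signed sum is $O(\log D)$.

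Remove minimal vanishing subsums from this sum until none is left. Such a subsum has terms from both sides, so their greatest common divisor is less than $g_0$. By Theorem 7.2(b) its terms are bounded. If $D$ is large, it is therefore in the cover and is not removed. Theorem 7.2(a) now gives $cD^{1/2}=O(\log D)$. So $D$ is bounded, and hence so is $d$. ∎

*Proof of Theorem 1.2.* Write two distinct multidegrees with the same Sullivan data as $\underline a\cup\underline c$ and $\underline a'\cup\underline c$, where $(\underline a,\underline a')$ is reduced.

Suppose that Proposition 7.3 applies to $(\underline a,\underline a')$. Adding the degrees $\underline c$ to $P$ only increases $m$. So Theorem 1.6 and Proposition 3.4 give a diffeomorphism.

Now let $(\underline a,\underline a')$ be one of the finitely many remaining pairs. By Lemma 7.1, both types have a good factor and the fibre has genus $1+W(s-2)/2\ge16$. By Propositions 3.2 and 3.3 and Lemma 2.3, the two factorisations are joined by a derivation of some finite width. As in the proof of Theorem 1.6, their $m$th powers are Hurwitz equivalent for all large $m$. By Proposition 3.4, with $P=X_2(\underline c)$, the surfaces are diffeomorphic for all but finitely many $\underline c$.

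Thus only finitely many pairs of multidegrees remain. ∎

*Proof of Corollary 1.3.* Theorem 1.2 gives (3)⇒(1).

If $d$ is large and (1) holds, then both surfaces have large Euler characteristic, so both are minimal of general type with $p_g>0$. Their Seiberg–Witten basic classes are plus and minus the canonical class [Wi]. This gives (2).

The class $H$ is primitive, so the canonical class has divisibility $|s-3|$. The homeomorphism type determines $\chi$, the signature and $c_1^2=d(s-3)^2$. So (2) determines $d$, and then $s_2$, which gives (3). ∎
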